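\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\def\R{{\mathbb R}}
\def\e{{\mathfrak e}}
\def\calH{{\mathcal H}}
\def\calD{{\mathcal D}}
\def\eps{\varepsilon}
\def\del{\partial}
\def\les{\lesssim}
\def\rH{r_{\calH}}
\def\rO{r_{\rm out}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}

\numberwithin{equation}{section}

\begin{document}

\title[Final state and decay of charged scalar waves]{On the final state and pointwise decay of self-gravitating charged scalar waves outside a black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the final state of spherically symmetric black holes for the Einstein--Maxwell equations coupled to a massless charged scalar field, with no smallness assumption on the data or on the coupling constant. We prove a dichotomy: either the exterior contains spheres that approach extremality at late times, or it converges, up to and including the event horizon, to a subextremal Reissner--Nordstr\"om solution whose mass is the final Bondi mass. For weak coupling and large data whose horizon radius exceeds the mass, we exclude the first alternative and prove pointwise decay at the rate $v^{-2+}$. The region near the horizon selects the final state, while the far field fixes its mass and the rate. No mode stability result is used. The argument rests on a time-dependent bound of Buchdahl type and on a rigidity theorem for solutions that send no radiation across the horizon.
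\end{abstract}

\maketitle

\section{Introduction}

The question of how a black hole sheds a perturbation goes back to Price~\cite{Price}. For linear waves on a fixed background it has been answered in detail. Donninger, Schlag and Soffer~\cite{DSS} proved $t^{-3}$ decay for scalar perturbations of Schwarzschild without symmetry, along with bounds for electromagnetic and gravitational ones. See \cite{Tat}, \cite{AAG}, \cite{Hin22} for other backgrounds and precise asymptotics, and \cite{Hin26}, \cite{Sze} for the nonlinear stability of Kerr. Price's question, however, was about gravitational collapse, where nothing is small and the background is not given. In that setting it was answered for a \emph{neutral} scalar field in spherical symmetry by Christodoulou~\cite{Chr} and by Dafermos and Rodnianski~\cite{DR05}. Here we treat a \emph{charged} field. This is the standard spherically symmetric substitute for rotating collapse, since the charge of the black hole, like angular momentum, can be gained and lost.

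The equations are
\begin{equation}\label{eq:system}
\begin{gathered}
R_{\mu\nu}=2\Re(D_\mu\phi\overline{D_\nu\phi})+2\mathcal F_{\mu\alpha}\mathcal F_\nu{}^\alpha-\tfrac12g_{\mu\nu}\mathcal F_{\alpha\beta}\mathcal F^{\alpha\beta},\\
\nabla^\mu\mathcal F_{\mu\nu}=\e\,\Im(\bar\phi D_\nu\phi),\qquad D^\mu D_\mu\phi=0,
\end{gathered}
\end{equation}
where $\mathcal F=d\mathcal A$, $D=\nabla+i\e\mathcal A$ and $\e\in\R$. We write
\[
g=-\Omega^2du\,dv+r^2g_{S^2},\qquad \mathcal F=\frac{\Omega^2Q}{2r^2}\,du\wedge dv,\qquad F:=1-\frac{2m}{r}:=g(\nabla r,\nabla r),
\]
so that $Q$ is the charge and $m$ the Hawking mass of a sphere. Let $C_u$ denote the outgoing cones. An \emph{exterior} is a smooth solution on $\{0\le u\le u_\calH,\ v_0\le v<\infty\}$ such that
\begin{enumerate}
\item[(i)] $\del_ur<0$ and $\del_vr\ge0$;
\item[(ii)] $r\to\infty$ along $C_u$ for $u<u_\calH$, while $r$ has a finite limit $r_+$ along the event horizon $\calH:=C_{u_\calH}$;
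\item[(iii)] $|D_v(r\phi)|\les r^{-2}\del_vr$ on $C_0$.
\end{enumerate}
The Bondi mass $M(u)$, the limit of $m$ along $C_u$, is finite and nonincreasing. Put $M_0=M(0)$ and $M_\infty=\lim_{u\to u_\calH}M(u)$. Let $\lambda=\del_vr$ and $\kappa=-\Omega^2/(4\del_ur)$. We normalize $v\in[1,v_*)$ by $\kappa=1$ on $\calH$, and from now on use $(v,r)$ as coordinates. Then
\[
g=-4\kappa\lambda\,dv^2+4\kappa\,dv\,dr+r^2g_{S^2},\qquad \lambda=\kappa F,
\]
and $L:=\del_v+\lambda\del_r$ generates the outgoing cones. The Reissner--Nordstr\"om solution corresponds to $\phi=0$, $\kappa=1$, constant $Q$, and $\lambda=1-2M/r+Q^2/r^2$.

\begin{thm}\label{thm:main}
Let $\e\in\R$ be arbitrary, and consider an exterior such that
\begin{equation}\label{eq:nonext}
\liminf_{v\to v_*}\ \min_r\ \max\Big\{1-\frac{2m}{r},\ 1-\frac{Q^2}{r^2}\Big\}>0.
\end{equation}
Then $v_*=\infty$, the charge has a limit $Q_\infty$ along $\calH$, and
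\[
|Q_\infty|<M_\infty,\qquad r_+=M_\infty+\sqrt{M_\infty^2-Q_\infty^2}.
\]
Let $F_\infty=1-2M_\infty/r+Q_\infty^2/r^2$. As $v\to\infty$ one has $\sup_r|\phi|\to0$ and, for all $R$ and $j\ge0$,
\begin{equation}\label{eq:conv}
\sup_{r\le R}\Big(|D_r^j\phi|+|\del_r^j(\kappa-1)|+|\del_r^j(\lambda-F_\infty)|+|\del_r^j(Q-Q_\infty)|\Big)\to0 .
\end{equation}
The suprema include the horizon.
\end{thm}

Condition~\eqref{eq:nonext} fails exactly when there is a sequence of spheres, at later and later times, with $2m/r\to1$ and $\liminf|Q|/r\ge1$. It follows from the conclusion of the theorem, so it is necessary as well as sufficient. It cannot be dropped, since extremal black holes do form from regular data for~\eqref{eq:system}, as Kehle and Unger showed~\cite{KU}. A non-extremality assumption also appears in~\cite{DR05}.

We next give two conditions on the data that imply \eqref{eq:nonext}. By scaling, let $M_0=1$. We say that the data are \emph{bounded by $\Lambda$} if
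\begin{itemize}
\item $|\e|\le\Lambda$, and $|D_L(r\phi)|\le\Lambda r^{-2}\lambda$ on $C_0$;
\item the cone $v=1$ meets $\calH$ at a radius $\ge\Lambda^{-1}$ and meets $C_0$ at a radius in $[5,\Lambda]$;
\item $|m|+|Q|+|\phi|+|D_r\phi|\le\Lambda$ on that cone.
\end{itemize}
Every exterior has data bounded by some $\Lambda$, after an initial range of $v$ is discarded. For weak coupling we also obtain a rate.

\begin{thm}\label{thm:main2}
For all $\Lambda$ and $0<\delta<\frac14$ there is $\e_0>0$ with the following property. Suppose that the data are bounded by $\Lambda$, that $r\ge1+\Lambda^{-1}$ on the cone $v=1$, and that $|\e|\le\e_0$. Then \eqref{eq:nonext} holds, and for every $R$,
\begin{align}
\sup_{r\le R}\big(|\phi|+|D_r\phi|+|D_L\phi|\big)&\les v^{-2+2\delta},\label{eq:rate1}\\
\sup_{r\le R}\big(|\kappa-1|+|\lambda-F_\infty|+|Q-Q_\infty|\big)&\les v^{-3+4\delta}.\label{eq:rate2}
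\end{align}
On the outgoing cone issuing from the sphere $(v,5)$ one has $|r\phi|\les v^{-1+\delta}$. The implicit constants depend on the solution. Moreover, $Q_\infty$ differs from the initial charge of $\calH$ by at most $C(\Lambda)|\e|$.
\end{thm}

The data need not be close to a stationary solution. The threshold $r>M_0$ is the natural one, as a Reissner--Nordstr\"om black hole is subextremal exactly when $r_+>M$. The exponent predicted for small $\e Q_\infty$ is $1+\sqrt{1-4\e^2Q_\infty^2}$, see Hod and Piran~\cite{HP}, and it tends to $2$ as $\e\to0$. The second condition allows strong coupling.

\begin{prop}\label{prop:schw}
For every $\Lambda$ there is $\eta>0$ such that \eqref{eq:nonext} holds whenever the data are bounded by $\Lambda$ and $m\ge1-\eta$ on the cone $v=1$.
\end{prop}

The closest earlier results are the following. In \cite{Chr}, \cite{DR05} and in the work of Luk and Oh~\cite{LO} the field is neutral, so $Q$ is constant. Van de Moortel~\cite{VdM22} proved decay for small, weakly charged solutions of the Maxwell--scalar field system on a \emph{fixed} Reissner--Nordstr\"om metric. Gajic~\cite{Gaj} treats the \emph{linear} charged equation on that background. We are not aware of an earlier convergence theorem for the coupled system~\eqref{eq:system} with $\e\ne0$ and general data.

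Our results have three limitations. Unlike \cite{DSS}, they assume spherical symmetry. We do not describe the solutions that violate \eqref{eq:nonext}. Finally, we obtain a rate only for weak coupling, and we prove no lower bound.

\subsection{Cauchy data and the black hole interior}

Consider spherically symmetric, asymptotically flat Cauchy data without antitrapped spheres and with compactly supported scalar field. If the development contains a trapped sphere, then by Kommemi~\cite{Kom} it contains an exterior in our sense, with $C_0$ any cone beyond the support of the data. The lower bound on $r$ in Theorem~\ref{thm:main2} holds if the continuation of the cone $v=1$ reaches a trapped sphere of radius at least $1+\Lambda^{-1}$.

Decay along $\calH$ is the input needed to study the interior. Van de Moortel~\cite{VdM18} proved the following for solutions that continue smoothly across $\calH$. Suppose that $v_*=\infty$, that $0<|Q_\infty|<r_+$, and that $|\phi|+|D_L\phi|\les v^{-s}$ on $\calH$ for some $s>1$. Then a Cauchy horizon emanates from timelike infinity, and the metric extends continuously across it. Theorem~\ref{thm:main2} verifies the decay hypothesis.

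\begin{cor}
If an exterior as in Theorem~\ref{thm:main2} is part of a smooth maximal development and $Q_\infty\ne0$, then the black hole has a nonempty Cauchy horizon across which the metric extends continuously.
\end{cor}

\subsection{Strategy of proof of Theorems~\ref{thm:main} and~\ref{thm:main2}}

Electric repulsion opposes gravity, and the scalar field can extract Coulomb energy from the black hole. We therefore have no coercive Morawetz estimate for general $\e$, and we argue by compactness and rigidity.

The main danger is charged matter hovering outside $\calH$ on the verge of forming a second horizon. This would make the red-shift factor $\kappa$ unbounded and cut $\calH$ off from the far field. Section~\ref{sec:near} rules it out. We apply a red-shift multiplier, as in Dafermos and Rodnianski~\cite{DR09}, and observe a cancellation. Once the Lorentz force is integrated by parts and the Einstein equations are used, the charge drops out of the surface gravity term. The result is a time-dependent relative of the bounds of Buchdahl~\cite{Buch} and Andr\'easson~\cite{And} for static stars.

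Late-time translates are then compact, and their limits have no flux through the horizon. In Section~\ref{sec:rigid} we show that such limits are static by solving the equations sideways, in $r$. Exchanging space and time in this way is familiar from one-dimensional problems, see~\cite{KK}. Static limits have no scalar hair, by an argument in the spirit of Mayo and Bekenstein~\cite{MB}.

To identify the mass and show that the charge converges, we prove in Section~\ref{sec:far} that no energy lingers at large radii. This uses a time-dependent version of the $r^p$ weights of~\cite{DR10}. Such weights were applied to large Maxwell--Klein--Gordon fields by Yang~\cite{Yang}.

For weak coupling, Section~\ref{sec:weak} bounds the charge and controls the far field by the near field. The near field is then estimated by a blow-up argument of the kind used by Simon~\cite{Sim}. As in~\cite{DSS}, the exponent comes entirely from the far field.

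\subsection{The equations in ingoing coordinates}

An exterior occupies the set $\calD=\{1\le v<v_*,\ \rH(v)\le r\le\rO(v)\}$. Its lateral boundaries $\calH$ and $C_0$ are integral curves of $L$. We call such curves \emph{rays}. Choose the gauge in which $\mathcal A(\del_r)=0$ and $a:=\e\mathcal A(L)$ vanishes on $\calH$. Set
\[
\psi=r\phi,\quad z=r\del_r\phi,\quad\theta=r(L+ia)\phi,\quad h=(L+ia)\psi=\theta+\lambda\phi,\quad q=Q^2/r^2 .
\]
The double null form of \eqref{eq:system}, see \cite{Kom}, \cite{KU}, becomes the radial equations
\begin{equation}\label{eq:rad}
\begin{aligned}
\del_r\phi&=z/r,&\del_r\kappa&=\kappa|z|^2/r,&\del_r(r\lambda)&=\kappa(1-q),\\
\del_rQ&=-\e r\,\Im(\phi\bar z),&\del_ra&=-2\e\kappa Q/r^2,&\del_r\theta&=-(\lambda z+i\e\kappa Q\phi)/r,
\end{aligned}
\end{equation}
the transport equations
\begin{align}
Lz+(\lambda_r+ia)z&=(-\theta+i\e\kappa Q\phi)/r,\label{eq:z}\\
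LQ&=\e r\,\Im(\phi\bar\theta)=\e\,\Im(\psi\bar h),\label{eq:LQ}
\end{align}
where $\lambda_r=\del_r\lambda$, and the mass equations
\begin{equation}\label{eq:mass}
2\del_rm=F|z|^2+q,\qquad 2Lm=|\theta|^2/\kappa+\lambda q .
\end{equation}
They imply
\begin{gather}
\lambda_r=\kappa(1-q-F)/r,\qquad LF=F\lambda_r-|\theta|^2/(\kappa r),\label{eq:LF}\\
|\theta|^2/\kappa=2\del_vm+\lambda F|z|^2,\label{eq:flux}\\
\del_rh=(\lambda_r-i\e\kappa Q/r)\phi .\label{eq:h}
\end{gather}

By (iii) and \eqref{eq:LQ}, $\psi$ and $Q$ are bounded on $C_0$. Hence so is $m$, by \eqref{eq:mass}. Since $m$ is monotone along both families of cones, $m(1,\rH(1))\le m\le M_0$ on $\calD$. Therefore
\begin{equation}\label{eq:energy}
0\le F\les1,\qquad\kappa\ge1,\qquad\int(F|z|^2+q)\,dr\les1,\qquad\int_\calH|\theta|^2\,dv\les1 .
\end{equation}
We also have $\rH\le2M_0$. Otherwise $F$ would eventually be bounded below, so $\kappa\les1$ by \eqref{eq:rad} and \eqref{eq:energy}. Then $\rO'\les\rH'$, contradicting~(ii).

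\subsection{Notations}

In Sections~\ref{sec:near}--\ref{sec:weak} we assume that $M_0=1$, that the data are bounded by $\Lambda$, and that for some $0<\eps<1$
\begin{equation}\label{eq:S}
\max\{F,\,1-q\}\ge\eps
\end{equation}
on the time interval under consideration. Thus $\rH\le2$, $\rO\ge5$, and $\lambda\ge F\ge\frac12$ for $r\ge4$. Unless stated otherwise, the constants $c$, $C$ and those implicit in $\les$ depend only on $\Lambda$ and $\eps$. Subscripts indicate further dependence. Integrals in $r$ without limits extend over $[\rH(v),\rO(v)]$. A subscript $\calH$ denotes the value on the horizon.

\section{The near field and the red-shift}\label{sec:near}

\subsection{A bound of Buchdahl type}

The endpoints $\rH$ and $\rO$ move along $L$, so $\frac{d}{dv}\int f\,dr=\int(Lf+\lambda_rf)\,dr$. By \eqref{eq:z} and the equation for $\del_rQ$,
\[
L|z|^2=-2\lambda_r|z|^2-2r^{-1}\Re(\bar z\theta)+\kappa r^{-2}\del_r(Q^2).
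\]
Hence, for any weight $w(r)$, the function $I(v)=\int w|z|^2\,dr$ satisfies
\begin{equation}\label{eq:I}
I'=\int\Big[(\lambda w'-\lambda_rw)|z|^2-\frac{2w}{r}\Re(\bar z\theta)+\frac{w\kappa}{r^2}\del_r(Q^2)\Big]dr .
\end{equation}

\begin{lemma}\label{lem:buch}
If \eqref{eq:S} holds for $1\le v\le T$, then on this interval, uniformly in $T$,
\begin{equation}\label{eq:apriori}
\int|z|^2dr\les1,\quad\kappa\les1,\quad|\phi|+q\les r^{-\frac12},\quad|\lambda_r|\les r^{-2}+q/r\les r^{-\frac32}.
\end{equation}
If \eqref{eq:S} holds on all of $\calD$, then $v_*=\infty$.
\end{lemma}

\begin{proof}
Take $w=(5-r)_+^N$ with $N\ge3$, so that $w\le5|w'|/N$. Integrating by parts, using $\del_r\kappa=\kappa|z|^2/r$, and dropping the nonpositive term at $\calH$, we get
\[
\int\frac{w\kappa}{r^2}\del_r(Q^2)\le-\int\frac wr\kappa q|z|^2+\int\Big(|w'|+\frac{2w}{r}\Big)\kappa q .
\]
By \eqref{eq:LF}, the first term on the right cancels the contribution of $q$ to $-\lambda_rw|z|^2$. Thus
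\begin{equation}\label{eq:I2}
I'\le-\int\Big(|w'|-\frac wr\Big)\lambda|z|^2-\int\frac wr\kappa|z|^2+\int\Big(|w'|+\frac{2w}{r}\Big)\kappa q+2\int\frac wr|z||\theta| .
\end{equation}
Two further integrations by parts give
\begin{gather*}
\int\frac wr\kappa|z|^2=\int w\,\del_r\kappa=\int|w'|\kappa-w(\rH),\\
\int|w'|\kappa(1-q)=J-\big(|w'|r\lambda\big)_\calH,\qquad J:=\int w''r\lambda\ge0 .
\end{gather*}
Let $0<\eta<\frac12$. We apply the first identity to the fraction $1-2\eta$ of the second integral in \eqref{eq:I2}. For the last integral we use $2|z||\theta|\le\eta\kappa|z|^2+\eta^{-1}|\theta|^2/\kappa$ and \eqref{eq:flux}. Since $\lambda_\calH=F_\calH\les1$, this yields
\begin{multline}\label{eq:I3}
I'\le-\eta\int\frac wr\kappa|z|^2-\Big(1-\frac{C}{\eta N}\Big)\int|w'|\lambda|z|^2-J\\
+C\Big(\eta+\frac1N\Big)\int|w'|\kappa(1+q)+\frac2\eta\int\frac wr\del_vm+C_N .
\end{multline}

We claim that $\int|w'|\kappa(1+q)\les J$, uniformly in $N$. Let $S=\{q>1-\eps\}$. By \eqref{eq:S}, $\kappa\le\lambda/\eps$ on $S$. Since $1+q\le\frac2\eps(1-q)+\frac3\eps q\,1_S$,
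\[
\int|w'|\kappa(1+q)\le\frac2\eps J+\frac{3}{\eps^2}\int|w'|\lambda q .
\]
Moreover, $\del_r(r\lambda)\ge-\kappa q1_S\ge-\frac{q}{\eps r}\,r\lambda$, and $\int q\les1$. So $r\lambda(v,r)\les s\lambda(v,s)$ for $s\ge r$. It follows that $|w'(r)|\lambda(v,r)=\lambda(v,r)\int_r^5w''\,ds\les J$. This proves the claim.

Choose $\eta$ small and then $N$ large. The second, third and fourth terms in \eqref{eq:I3} then have a nonpositive sum. Also, $\int\frac wr\del_vm=\frac{d}{dv}\int\frac wrm+O(1)$ and $\int\frac wrm=O(1)$. Therefore $\tilde I=I-\frac2\eta\int\frac wrm$ satisfies $\tilde I'\le-c\tilde I+C$, and $I\les1$. For $r\ge4$ we use \eqref{eq:energy}. This gives $\int|z|^2\les1$, and hence $\kappa\les1$.

Integrating $\del_r\phi=z/r$ inward from $C_0$ gives $|\phi|\les r^{-1/2}$. Then
\[
|\del_r(r^{-3/2}Q^2)|\les q+\sqrt q\,|z|,
\]
and the right side has bounded integral. Thus $Q^2\les r^{3/2}$. The bound on $\lambda_r$ follows from \eqref{eq:LF}. Finally, $\rO'=\lambda\les1$ and $\rO\to\infty$, so $v_*=\infty$.
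\end{proof}

\subsection{Pointwise bounds}

From here to the end of Section~\ref{sec:far}, \eqref{eq:S} is assumed on all of $\calD$.

\begin{lemma}\label{lem:red}
Along any ray segment contained in $\{r\le R\}$,
\begin{equation}\label{eq:red}
\int_{v'}^v\lambda_r\ge c\,(v-v')-C_R .
\end{equation}
For every $j\ge0$ the functions $\del_r^jz$ and $\del_r^j(\phi,\kappa,\lambda,Q,a,\theta-\theta_\calH)$ are bounded on $\calD\cap\{r\le R\}$, by constants that may depend on the solution.
\end{lemma}

\begin{proof}
Where $F\le\eps/2$ we have $r\le4$ and, by \eqref{eq:S} and \eqref{eq:LF}, $\lambda_r\ge\eps/8$. Elsewhere $dr/dv=\lambda\ge\eps/2$, so the ray spends a time at most $2R/\eps$ there, during which $\lambda_r\ge-C$. This proves \eqref{eq:red}.

The six functions $\phi,\dots,\theta-\theta_\calH$ are bounded by \eqref{eq:rad} and \eqref{eq:apriori}. So the right side of \eqref{eq:z} is $O(1+|\theta_\calH(v)|)$, where $\theta_\calH\in L^2$. Integrating along rays from $v=1$ and using \eqref{eq:red}, we find that $z$ is bounded.

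If $z,\dots,\del_r^{j-1}z$ are bounded, then by \eqref{eq:rad} so are the first $j$ derivatives of the six functions and of $\lambda_r$. Since $[\del_r,L]=\lambda_r\del_r$,
\begin{equation}\label{eq:zj}
L\del_r^jz+\big((j+1)\lambda_r+ia\big)\del_r^jz=O(1+|\theta_\calH(v)|).
\end{equation}
The same integration bounds $\del_r^jz$.
\end{proof}

\subsection{Convergence at bounded radii}

For $e\in\R$ let
\[
F_e(r)=1-\frac{r_++e^2/r_+}{r}+\frac{e^2}{r^2}.
\]

\begin{prop}\label{prop:local}
For all $R$ and $j$, as $v\to\infty$,
\[
\sup_{r\le R}\big|\del_r^j\big(\phi,\ \kappa-1,\ Q-Q_\calH(v),\ \lambda-F_{Q_\calH(v)}\big)\big|\to0 .
\]
Moreover, $\limsup Q_\calH^2\le(1-\eps)r_+^2$.
\end{prop}

\begin{proof}
On $\calH$ we have $\lambda=F$, so \eqref{eq:LF} gives $\lambda_\calH'\le C\lambda_\calH$. Since $\int\lambda_\calH\,dv\le r_+$, it follows that $\lambda_\calH\to0$. With \eqref{eq:S}, this proves the last assertion.

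Let $v_n\to\infty$, and translate the solution by $v_n$. The translates of $\theta_\calH$ tend to zero in $L^2_{\rm loc}$. Since $|\phi_\calH'|+|Q_\calH'|\les|\theta_\calH|$, along a subsequence the translates of $\phi_\calH$ and $Q_\calH$ converge locally uniformly to constants.

By Lemma~\ref{lem:red} and \eqref{eq:zj}, the translates of each $\del_r^jz$ are bounded and equicontinuous on compact subsets of $\R\times[r_+,\infty)$. Passing to a further subsequence, they converge locally uniformly. By \eqref{eq:rad}, and because $\rH\to r_+$, so do the translates of $\phi,\kappa,\lambda,Q,a,\theta-\theta_\calH$ and of their $r$-derivatives.

The limit satisfies \eqref{eq:rad}--\eqref{eq:LQ} and $\theta=r(L+ia)\phi$ in the sense of distributions. It is $C^1$ by \eqref{eq:z} and \eqref{eq:rad}. It satisfies the hypotheses of Proposition~\ref{prop:rigid} below, and is therefore a Reissner--Nordstr\"om solution with $\lambda=F_e$, where $e=\lim Q_\calH(v_n)$. The sequence $v_n$ was arbitrary, so the claim follows on $[r_+,R]$. On the shrinking interval $[\rH,r_+]$ it follows from the bounds of Lemma~\ref{lem:red}.
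\end{proof}

\section{The far field}\label{sec:far}

Proposition~\ref{prop:local} still allows $Q_\calH$ to drift forever. The next lemma prevents this. It uses that the Coulomb energy enters the weighted estimate with a favorable sign, whatever the size of $\e$.

\begin{lemma}\label{lem:far}
There is $R_1$ such that every cone $C_u$ issuing from a sphere $(v_1,R_1)$ satisfies, uniformly in $v_1$,
\[
0\le M(u)-m\big|_{C_u\cap\{r=\rho\}}\les\rho^{-\frac12}\qquad\text{for all }\rho\ge R_1 .
\]
\end{lemma}

\begin{proof}
We work in $r\ge R_1\ge4$, where $\kappa$, $\lambda$ and $F$ are comparable to $1$. By \eqref{eq:h} and \eqref{eq:LQ},
\[
\del_r|h|^2=2\lambda_r\Re(\bar h\phi)+\kappa r^{-2}L(Q^2).
\]
For a weight $\chi(v,r)>0$ put $H=|h|^2/\lambda$ and $P=\chi q/F$. Using the formula for $LF$, we obtain
\begin{multline}\label{eq:farid}
\del_vP+\del_r(\lambda P-\chi H)=-H\del_r\chi+P\Big(L\log\chi-\frac{2\lambda}{r}\Big)\\
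+\frac{P|\theta|^2}{\lambda r}+\frac{\chi\lambda_r}{\lambda}\big(H-2\Re(\bar h\phi)\big).
\end{multline}
By \eqref{eq:apriori}, $|\theta|^2\les H+r^{-1}$ and
\[
|\lambda_r||h||\phi|\les(r^{-\frac52}+qr^{-\frac32})|h|\les r^{-\frac32}(H+q)+r^{-\frac72}.
\]
So the second line of \eqref{eq:farid} is at most $C\chi\big(r^{-3/2}(H+q)+r^{-7/2}\big)$. Choose
\[
\chi=(2-r^{-\frac14})\min\{1,r/\sigma\}^{\frac74},\qquad\sigma(v)=\rho+\tfrac1{20}(v_1-v)_+ .
\]
Then $\del_r\chi\ge\frac18r^{-5/4}\chi$. Since $\lambda\ge\frac12$,
\[
L\log\chi-\frac{2\lambda}{r}\le\frac{\frac74(\lambda+\frac1{20})-2\lambda}{r}+Cr^{-\frac54}\le-\frac{3}{80r}+Cr^{-\frac54}.
\]
For $R_1$ large, the right side of \eqref{eq:farid} is therefore at most $C\chi r^{-7/2}$.

Integrate over the part of $\calD\cap\{r\ge R_1\}$ that lies between $C_0$ and $C_u$ and has $v\le v_2$, and let $v_2\to\infty$. There is no flux of $P$ through rays. The flux of $P$ through $v=v_2$ and the flux of $H$ through $r=R_1$ have favorable signs. Hence
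\[
\int_{C_u,\,r\ge R_1}\!\!\chi H\,dv\le\int_{v=1}P\,dr+\int_{C_0}\chi H\,dv+\int_{r=R_1,\,v\le v_1}\!\!\lambda P\,dv+C\iint\chi r^{-\frac72}.
\]
We use $\chi\le2(r/\sigma)^{7/4}$. The first two terms are $O(\rho^{-7/4})$, by the bounds on the data. The third term, and the part $v\le v_1$ of the fourth, are bounded by $C\int^{v_1}\sigma^{-7/4}dv\les\rho^{-3/4}$. In the part $v>v_1$ we have $v-v_1\le2r$, so it is bounded by
\[
C\int_{R_1}^\infty\min\{1,r/\rho\}^{\frac74}r^{-\frac52}dr\les\rho^{-\frac32}.
\]
We conclude that $\int_\rho^\infty|h|^2dr\les\rho^{-3/4}$ along $C_u$ for all $\rho\ge R_1$.

Now integrate $|L|\psi||\le|h|$ and \eqref{eq:LQ} along $C_u$ over dyadic intervals. This gives $|\psi|\les r^{1/8}$ and $|Q|\les r^{1/4}$. By \eqref{eq:mass}, $0\le Lm\les|h|^2+r^{-7/4}+r^{-3/2}$, and the lemma follows.
\end{proof}

\section{Weak coupling}\label{sec:weak}

\subsection{A uniform bound on the charge}

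\begin{lemma}\label{lem:Q}
There is $\eps_0=\eps_0(\Lambda,\eps)>0$ with the following property. Suppose that \eqref{eq:S} and $|\e Q|\le\eps_0$ hold for $1\le v\le T$, and that $|\e|$ is sufficiently small in terms of $\Lambda$ and $\eps$. Then, uniformly in $T$,
\[
|\psi|+|Q|\les1\quad\text{for }v\le T,\qquad\int_1^T|\phi_\calH|^2dv\les1 .
\]
\end{lemma}

\begin{proof}
All integrals are restricted to $v\le T$. We first use \eqref{eq:I} with $w=e^{-Nr}$. As in the proof of \eqref{eq:red}, $N\lambda+\lambda_r\ge c+\frac N2\lambda$ for large $N$, with $c$ independent of $N$. Also $\kappa r^{-2}|\del_rQ^2|\les|\e||\phi||z|$. Therefore
\[
I'+\int w\Big(\frac c2|z|^2+\frac N2\lambda|z|^2+|\theta|^2\Big)\le C\int w\Big(\frac{|\theta|^2}{\kappa}+\e^2|\phi|^2\Big).
\]
Insert \eqref{eq:flux}, and fix $N$ so large that the term $\lambda F|z|^2$ is absorbed. At each fixed $r$ the integral of $\del_vm$ in $v$ is bounded. With $\Xi=\iint w(|z|^2+|\theta|^2+|\phi|^2)$, we get
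\begin{equation}\label{eq:mor}
\iint w(|z|^2+|\theta|^2)\les1+\e^2\Xi .
\end{equation}

Next let $R\ge\Lambda$, so that $R\ge\rO(1)$. Define
\[
B_h=\iint_{r\ge R}r^{\frac12}|h|^2,\qquad B_\psi=\iint_{r\ge R}r^{-\frac32}|\psi|^2,\qquad b_f=\int R^{\frac32}|f(v,R)|^2dv .
\]
By \eqref{eq:h} and \eqref{eq:apriori},
\begin{equation}\label{eq:gamma}
|\del_rh|\le\gamma r^{-2}|\psi|\quad\text{for }r\ge R,\qquad\gamma=C\big(R^{-\frac12}+\sup|\e Q|\big).
\end{equation}
Integrate $\del_r(r^{3/2}|h|^2)$ inward from $C_0$, either to $r=R$ or to a ray $\Gamma$ in $r\ge R$. This gives
\begin{equation}\label{eq:rp}
b_h+B_h+\int_\Gamma r^{\frac32}|h|^2dv\les1+\gamma\sqrt{B_hB_\psi}.
\end{equation}
For $R$ large, $G=r^{-1/2}|\psi|^2$ satisfies
\[
\del_vG+\del_r(\lambda G)=LG+\lambda_rG\le-\tfrac18r^{-\frac32}|\psi|^2+2r^{-\frac12}|\psi||h|
\]
in $r\ge R$. Integration yields $B_\psi\les b_\phi+B_h$. Since $\lambda\phi=h-\theta$, we also have $b_\phi\les b_h+b_\theta$. The constants so far do not depend on $R$. Fix $R$ and $\eps_0$ so that $\gamma$ is small. Then
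\begin{equation}\label{eq:rp2}
b_h+b_\phi+B_h+B_\psi\les1+b_\theta .
\end{equation}

The equation for $\del_r\theta$ gives
\[
|\theta(v,R)|^2\le C_R\int_{\rH}^R(|\theta|^2+|z|^2+\e^2|\phi|^2)\,dr,
\]
so $b_\theta\le C_R(1+\e^2\Xi)$ by \eqref{eq:mor}. Integrating $\del_r\phi=z/r$ from $r=R$, and noting that $\rO<R$ only for a bounded time, we get
\[
\iint w|\phi|^2\le C_R\Big(1+B_\psi+b_\phi+\iint w|z|^2\Big).
\]
Together with \eqref{eq:mor} and \eqref{eq:rp2}, this gives $\Xi\le C_R(1+\e^2\Xi)$. Hence $\Xi\les1$ for small $\e$.

The bound on $\phi_\calH$ follows from the Sobolev inequality in $r$. By \eqref{eq:rp} and Cauchy--Schwarz, $\int_\Gamma|h|\,dv\les1$ along every ray in $r\ge R$. Integrating $|L|\psi||\le|h|$ and \eqref{eq:LQ} bounds $\psi$ and $Q$ there. For $r\le R$ we use \eqref{eq:apriori}.
\end{proof}

\subsection{The far field in terms of the near field}

Now assume that \eqref{eq:S} and $|Q|\les1$ hold on all of $\calD$. Let $0<\delta<\frac14$, $s=2-2\delta$ and $K\ge1$. Put
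\[
\omega(v)=\min\{v,K\}^s,\qquad Y=\sup_{r\le R}\omega(v)|\phi|<\infty,
\]
where the supremum is also over all $v$. For $r\ge R\ge\Lambda$, let $\tau=\tau(v,r)$ be the time at which the ray through $(v,r)$ crosses $r=R$.

\begin{lemma}\label{lem:ptw}
There is $R=R(\Lambda,\eps,\delta)$ such that the following holds if $|\e|$ is sufficiently small in terms of $\Lambda,\eps,\delta$. The constants may depend on $\delta$, but not on $K$:
\begin{gather*}
\omega|h|\les(1+Y)r^{-\delta},\qquad\omega|\phi|\les(1+Y)r^{-\delta}\quad\text{for }r\le v/4,\\
\omega|\psi|\les(1+Y)v^s\tau^{-1+\delta}\quad\text{for }r\ge R,\\
\omega(|\phi|+|z|+|\theta|)\le C_{R'}(1+Y)\quad\text{for }r\le R',\ R'\text{ arbitrary}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $X$ be the supremum of $\omega r^\delta|h|$ over $r\ge R$, $v\le T$. Along a ray, $r-R\ge(v-\tau)/2$. Also $\omega(v)/\omega(v')\le(v/v')^s$ for $v'\le v$. Integrating $|L|\psi||\le|h|$ gives
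\[
\omega(v)|\psi(v,r)|\les RY\Big(\frac v\tau\Big)^s+X\int_\tau^v(v'-\tau)^{-\delta}\Big(\frac{v}{v'}\Big)^sdv' .
\]
If $r\le v/4$, then $\tau\ge v/2$. In general we extend the integral to infinity and use $s+\delta=2-\delta>1$. Thus
\begin{equation}\label{eq:psi}
\omega|\psi|\les(RY+X)\,r^{1-\delta}\quad(R\le r\le v/4),\qquad\omega|\psi|\les(RY+X)\,v^s\tau^{-1+\delta}.
\end{equation}

At fixed $v$ we have $|\del r/\del\tau|=\lambda(\tau,R)\exp\int_\tau^v\lambda_r\les1$, by \eqref{eq:apriori}. Moreover $r\le\rO(v)$, and $\rO(v)$ is comparable to $v$. Splitting the range of integration at $v/4$, we obtain
\begin{align*}
\omega(v)\int_r^{\rO}\frac{|\psi(v,r')|}{r'^2}\,dr'&\les(RY+X)\Big(\int_r^\infty r'^{-1-\delta}dr'+v^{s-2}\int_1^v\tau^{-1+\delta}d\tau\Big)\\
&\les\delta^{-1}(RY+X)\,r^{-\delta}.
\end{align*}
On $C_0$ one has $|h|\les v^{-2}$. Integrating \eqref{eq:gamma} inward gives $X\les1+\gamma\delta^{-1}(RY+X)$, with a constant independent of $R$ and $T$. Take $R$ large and $\e$ small. Then $X\le C_R(1+Y)$ for all $T$.

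For $r\le R$ we bound $h$ by \eqref{eq:h}. With \eqref{eq:psi} and $\theta=h-\lambda\phi$, this proves everything except the bound on $z$. That follows from \eqref{eq:z} and \eqref{eq:red}, because $\int_1^ve^{-c(v-v')}(v/v')^s\,dv'\les1$.
\end{proof}

\section{The proof of Theorems~\ref{thm:main} and~\ref{thm:main2}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale so that $M_0=1$. After discarding an initial range of $v$, the data are bounded by some $\Lambda$ and \eqref{eq:S} holds on $\calD$. By Lemma~\ref{lem:buch}, $v_*=\infty$.

Fix $\rho\ge R_1$. The cone through $(v,\rho)$ has $u\to u_\calH$ as $v\to\infty$. So Lemma~\ref{lem:far} gives $\limsup|m(v,\rho)-M_\infty|\les\rho^{-1/2}$. On the other hand, by Proposition~\ref{prop:local},
\[
2m(v,\rho)=r_++\frac{Q_\calH(v)^2}{r_+}-\frac{Q_\calH(v)^2}{\rho}+o(1).
\]
Letting $\rho\to\infty$ shows that $r_++Q_\calH^2/r_+\to2M_\infty$. Since $Q_\calH$ is continuous, it has a limit $Q_\infty$. We have $|Q_\infty|<r_+$ and $2M_\infty=r_++Q_\infty^2/r_+$. This gives $|Q_\infty|<M_\infty$, the formula for $r_+$, and $F_{Q_\infty}=F_\infty$. Now \eqref{eq:conv} is Proposition~\ref{prop:local}. Together with $|\phi|\les r^{-1/2}$, it implies $\sup_r|\phi|\to0$.
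\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:schw}]
Suppose that \eqref{eq:S} holds with $\eps=\frac14$ up to some time. By \eqref{eq:rad} and Lemma~\ref{lem:buch}, $Q$ is uniformly H\"older continuous in $r\in[\rH,5]$. By \eqref{eq:mass}, $\int q\,dr\le2\eta$. For small $\eta$ it follows that $q\le\frac12$ for $r\le5$. Since $F\ge\frac12$ for $r\ge4$, \eqref{eq:S} holds with $\eps=\frac12$. At $v=1$ the same argument applies with the bounds on the data in place of Lemma~\ref{lem:buch}. By continuity, \eqref{eq:S} holds for all times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
\emph{Non-extremality.} Put $\eps=1/(5\Lambda)$, and suppose that \eqref{eq:S} and $|\e Q|\le\eps_0$ hold for $v\le T$. By Lemma~\ref{lem:Q}, the second bound improves to $|\e Q|\le\eps_0/2$ for small $\e$.

To improve the first, let $(v,r_1)$ be a point with $v\le T$ and $F<2\eps$, and let $Q_1$ be its charge. Then $1+\Lambda^{-1}\le r_1\le4$. Follow the ingoing cone from this point out to $C_0$, and then $C_0$ to infinity. Along this path $2\,dm\ge q\,dr$. Also $|Q-Q_1|\les|\e|\rho$ as long as $r\le\rho$, by \eqref{eq:rad}, \eqref{eq:LQ} and \eqref{eq:apriori}. Hence
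\[
\frac{Q_1^2}{r_1}-\frac C\rho-C|\e|\rho\le\int_{r_1}^\rho q\,dr\le2-(1-2\eps)r_1 .
\]
Optimize in $\rho$ and note that $2/r_1-1\le1-5\eps$. We find $Q_1^2/r_1^2\le1-3\eps+C|\e|^{1/2}$. So for small $\e$, \eqref{eq:S} holds with $2\eps$ in place of $\eps$.

At $v=1$ both improved bounds follow in the same way from the bounds on the data. By continuity, \eqref{eq:S} and the conclusions of Lemma~\ref{lem:Q} hold on all of $\calD$. In particular Theorem~\ref{thm:main} applies, and
\[
|Q_\infty-Q_\calH(1)|\les|\e|\int|\phi_\calH||\theta_\calH|\,dv\les|\e| .
\]

\emph{Decay of the field.} Fix $R$ as in Lemma~\ref{lem:ptw}. We claim that if $\e_0$ is small enough, then $\sup_KY<\infty$ for every exterior as in the theorem. Suppose not. Then there is a sequence of such exteriors, with the same $\Lambda$ and with $\e_n\to0$, each having $\sup_KY=\infty$.

For the $n$th exterior choose $K_n$ and a point $(v_n,r_n)$ with $r_n\le R$ at which $\omega|\phi|\ge Y_n/2$. Since $|\phi|\les1$, both $Y_n$ and $v_n$ become arbitrarily large as $K_n$ increases. We may therefore arrange that $Y_n,v_n\ge n^2$, and that the expression \eqref{eq:conv} with $R=n$ and $j\le1$ is at most $1/n$ for $v\ge v_n-n$. The final parameters satisfy $1\le r_+\le2$ and $Q_\infty^2\le(1-\eps)r_+^2$. Along a subsequence they converge to those of a subextremal solution, whose metric function we denote by $F$.

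Consider
\[
\psi_n(v,r)=\omega(v_n)Y_n^{-1}\psi(v_n+v,r).
\]
One has $\omega(v_n+v)/\omega(v_n)\to1$ locally uniformly. By Lemma~\ref{lem:ptw}, the $\psi_n$ are uniformly bounded and Lipschitz on compact sets, up to the horizon. A subsequence converges locally uniformly to a limit $\psi_*$, and $\psi_*\not\equiv0$ by the choice of $(v_n,r_n)$.

The coefficients converge locally uniformly: $\lambda\to F$, $\lambda_r\to F'$, $a\to0$ and $\e\kappa Q\to0$. Passing to the limit in \eqref{eq:h} and in Lemma~\ref{lem:ptw}, we see that $\psi_*$ satisfies the hypotheses of Proposition~\ref{prop:linear} below. So $\psi_*\equiv0$, a contradiction. This proves the claim. Letting $K\to\infty$ in Lemma~\ref{lem:ptw} gives \eqref{eq:rate1} and the bound on $r\phi$.

\emph{Decay of the metric.} By \eqref{eq:LF}, $\lambda_\calH'=\lambda_r\lambda_\calH-|\theta_\calH|^2/\rH$, where $\lambda_r\ge c$ at late times. Since $\lambda_\calH$ is bounded, integration from infinity gives $\lambda_\calH\les v^{-2s}$. With \eqref{eq:LQ} it follows that
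\[
r_+-\rH+|Q_\calH-Q_\infty|\les v^{1-2s}=v^{-3+4\delta}.
\]
Integrating \eqref{eq:rad} from $\calH$ and using \eqref{eq:rate1} yields \eqref{eq:rate2}.
\end{proof}

\section{Rigidity of eternal solutions}\label{sec:rigid}

It remains to prove the two rigidity statements used above. Their proofs use only the equations and the argument for \eqref{eq:red}.

\begin{prop}\label{prop:rigid}
Consider a $C^1$ solution of \eqref{eq:rad}--\eqref{eq:LQ} on $\R\times[r_+,\infty)$, with $\theta=r(L+ia)\phi$, $\lambda\ge0$ and $m\le1$, which satisfies \eqref{eq:S} and \eqref{eq:apriori}. Suppose that $z$ and $\del_rz$ are bounded on $\R\times[r_+,R]$ for every $R$. Suppose also that on $r=r_+$ one has $\kappa=1$ and $\lambda=a=\theta=0$, and that $\phi$ and $Q$ are constant there. Then $\phi=0$, $\kappa=1$, $Q$ is a constant $e$, and $\lambda=F_e$.
\end{prop}

\begin{proof}
\emph{The solution is static.} Fix $t\in\R$ and write $\tilde f(v,r)=f(v+t,r)-f(v,r)$. The vector $U=(\phi,\kappa,\lambda,Q,a,\theta)$ solves the ordinary differential equations \eqref{eq:rad}, with initial values independent of $v$. By Gronwall's inequality,
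\[
|\tilde U(v,r)|\le C_R\int_{r_+}^r|\tilde z(v,r')|\,dr',\qquad r\le R .
\]
Now $\lambda_r$ is a smooth function of $(r,U)$, and $z$, $\del_rz$ are bounded. So \eqref{eq:z} gives
\[
|L\tilde z+(\lambda_r+ia)\tilde z|\le C_R|\tilde U| .
\]
The backward ray from $(v,r)$ exists for all time and stays in $[r_+,r]$. The bound \eqref{eq:red} holds along it, with the same proof. Let $Z(r)$ be the supremum of $|\tilde z|$ over $\R\times[r_+,r]$. Integrating along the ray from $v=-\infty$ gives $Z(r)\le C_R\int_{r_+}^rZ$. Hence $Z=0$, and all quantities are independent of $v$.

\emph{There is no hair.} Primes now denote $r$-derivatives, and $\theta=\lambda z+ia\psi$. At a zero of $\lambda$ one has $(r\lambda)'\ge\eps$, by \eqref{eq:S}. Since $\lambda\ge0$, it follows that $\lambda>0$ for $r>r_+$.

Suppose first that $a\equiv0$. Then $\e Q\equiv0$ and $(r\theta)'=\theta-\lambda z=0$. Hence $\theta=0$ and $z=0$. So $\phi$ is constant, and it vanishes by \eqref{eq:apriori}.

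Suppose now that $a\not\equiv0$, so that $\e\ne0$. Comparing $LQ=\lambda Q'$ with \eqref{eq:rad} and \eqref{eq:LQ} gives $\Im(\phi\bar\theta)=-\lambda\Im(\phi\bar z)$. On the other hand, $\Im(\phi\bar\theta)=\lambda\Im(\phi\bar z)-ar|\phi|^2$. Thus
\begin{equation}\label{eq:current}
2\lambda\Im(\phi\bar z)=-2\Im(\phi\bar\theta)=ar|\phi|^2 .
\end{equation}
It follows that
\[
(-\e aQ)'=\frac{2\e^2\kappa Q^2}{r^2}+\frac{\e^2a^2|\psi|^2}{2\lambda}\ge0,\qquad(a^2)'=\frac{4\kappa}{r^2}(-\e aQ).
\]
As $a(r_+)=0$, the function $|a|$ is nondecreasing. So it is bounded below for large $r$.

By \eqref{eq:current}, $|a\psi|\le2\min\{\lambda|z|,|\theta|\}$, and hence $|\theta|\le3\lambda|z|$. For large $r$ we conclude that $|\psi|\les|h|\les|z|$. In particular, $h\in L^2$. But \eqref{eq:h} and \eqref{eq:apriori} give $|h'|\les r^{-5/4}|\psi|\les r^{-5/4}|h|$. So either $|h|$ has a nonzero limit, or $h$ vanishes for large $r$. Only the second case is possible, and then $\phi$ and $\theta$ vanish for large $r$. They solve a linear system of ordinary differential equations that is regular for $r>r_+$. Therefore $\phi\equiv0$.

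In both cases the remaining assertions follow by integrating \eqref{eq:rad}.
\end{proof}

\begin{prop}\label{prop:linear}
Let $F=1-2M/r+e^2/r^2$ with $|e|<M$ and largest zero $r_+$, and let $V=F'/r$. Let $\psi$ be locally Lipschitz on $\R\times[r_+,\infty)$, and put $h=(\del_v+F\del_r)\psi$. Suppose that
\[
\del_rh=V\psi,\qquad|h|+|\psi|/r\les r^{-\delta}
\]
for some $\delta>0$, and that $\del_r\psi$ is bounded on $\R\times[r_+,R]$ for every $R$. Then $\psi=0$.
\end{prop}

\begin{proof}
After convolving in $v$, we may assume that all $v$-derivatives of $\psi$ satisfy the same hypotheses. Then $\psi$ is smooth for $r>r_+$. Note that $0<V\les r^{-3}$. We have $h=-\int_r^\infty V\psi=O(r^{-1-\delta})$. Integration along rays shows that $\psi$ is bounded, and then $h=O(r^{-2})$.

The equation can be written as $L\del_r\psi+F'\del_r\psi=V\psi$, with $F'>0$. Hence
\begin{equation}\label{eq:linred}
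\del_r\psi(v,r)=\int_{-\infty}^v\exp\Big(-\int_{v'}^vF'\Big)V\psi\,dv',
\end{equation}
where the integrals are taken along the ray through $(v,r)$. We also have the energy identity
\[
\del_v\big(F|\del_r\psi|^2+V|\psi|^2\big)=\del_r\big(|h|^2-F^2|\del_r\psi|^2\big).
\]
Let $\Gamma_\tau$ be the ray issuing from $(\tau,2r_+)$, and set
\[
E(\tau)=\int_{r_+}^{2r_+}\big(F|\del_r\psi|^2+V|\psi|^2\big)(\tau,r)\,dr+\int_{\Gamma_\tau}\big(|h|^2+FV|\psi|^2\big)\,dv .
\]
Then $E$ is bounded, and for $\tau_1<\tau_2$,
\[
E(\tau_2)+\int_{\tau_1}^{\tau_2}|\del_v\psi(v,r_+)|^2dv\le E(\tau_1).
\]
So $\del_v\psi(\cdot,r_+)\in L^2(\R)$.

Let $\psi_-$ be a locally uniform limit of translates $\psi(\tau_n+\cdot,\cdot)$ with $\tau_n\to-\infty$. Then $f=\del_v\psi_-$ is a solution that vanishes on $r=r_+$. Let $Z(r)$ be the supremum of $|\del_rf|$ over $\R\times(r_+,r]$. By \eqref{eq:linred}, $Z(r)\le C_R\int_{r_+}^rZ$ for $r\le R$. Thus $f=0$ and $\psi_-$ is static. Consequently $r^2F\del_r(\psi_-/r)$ is constant, and it vanishes at $r_+$. Since $\psi_-$ is bounded, $\psi_-=0$.

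Therefore $\psi(\tau+\cdot,\cdot)\to0$ locally uniformly as $\tau\to-\infty$. By the integral formulas for $h$ and $\del_r\psi$ and dominated convergence, $E(\tau)\to0$ as $\tau\to-\infty$. As $E$ is nonincreasing, it vanishes identically, and $\psi=0$.
\end{proof}

\end{document}
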